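# DATA-DRIVEN SMOOTH TESTS ARE NEARLY RATE-OPTIMAL AGAINST EVERY CLASS OF ALTERNATIVES

Claude

*Autonomous unpublished manuscript*

Smooth specification tests select one quadratic form in the residuals by a penalized criterion. They are known to be rate-optimal for particular smoothness classes. We show that, up to a factor $n^{o(1)}$, they are optimal for all classes. Given any test of a parametric regression model, on any design, there is a smooth test that detects every alternative the first one detects, once the noise variance is divided by $\exp\{(\ln n)^{1/2+o(1)}\}$. The minimax detection threshold of an arbitrary subset of $\mathbb R^n$ is therefore determined, to the same accuracy, by its coverings with linear subspaces. A loss of order $\ln n/\ln\ln n$ is unavoidable. The proof rests on a noise sensitivity inequality for convex functions of a Gaussian vector.

*AMS 2020 subject classifications.* Primary 62G10; secondary 62G08, 62C20, 60E15.

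*Key words and phrases.* Specification testing, minimax separation rate, selection methods, nonlinear widths, noise sensitivity.

**1. Introduction.** Let $Y_i=m(X_i)+\varepsilon_i$, $i=1,\dots,n$, with independent centered errors. We argue given the design, which is arbitrary, and identify a function with the vector of its values at $X_1,\dots,X_n$. The hypothesis under test is

$$H_0:\ m\in\mathcal M_0=\{\mu(\cdot;\theta):\theta\in\Theta\}.\tag{1.1}$$

The standard tests of (1.1) project the parametric residuals on several approximating spaces and let the data choose among the resulting quadratic forms. Spokoiny (1996), Horowitz and Spokoiny (2001), Baraud, Huet and Laurent (2003) and Guerre and Lavergne (2005) showed that procedures of this kind attain optimal adaptive rates over smoothness classes. Two questions remain. Is there a class of alternatives against which some quite different statistic, such as a cubic form or a mixture likelihood ratio, does substantially better than every smooth test? And which feature of a general class determines its optimal rate?

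For estimation, the second question is answered by metric entropy; see Birgé (1983), Yang and Barron (1999) and Neykov (2022). For testing, rates have been obtained one family at a time. The known cases include ellipsoids [Ermakov (1991), Wei and Wainwright (2020)], Besov and $\ell_p$ bodies [Lepski and Spokoiny (1999), Baraud (2002), Ingster and Suslina (2003)], certain cones [Wei, Wainwright and Guntuboyina (2019)] and quadratically convex orthosymmetric sets [Li and Neykov (2023)].

Two recent papers are closest to this one. Jia and Polyanskiy (2025) set an entropy-type characterization of testing complexity as a long-term goal, and obtain inequalities for orthosymmetric convex sets. Abdalla, Paouris and Vershynin (2026) ask for a geometric description of the detection radius of an arbitrary subset of the sphere. They match the second moment lower bound under a coordinatewise regularity condition, and note that their covering number bound can be off by a power of $n$.

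We answer both questions up to a factor $n^{o(1)}$. First, every test is dominated to this accuracy by a smooth test, simultaneously over all the alternatives it detects. No smoothness, convexity or symmetry is assumed. Second, the detection threshold of any set is given by a geometric index, which balances the number of subspaces needed to capture the set against their dimensions. Third, a minimax lower bound can be established by checking the tails of quadratic forms under a prior, without computing a likelihood ratio.

These results identify the exponent of every polynomial rate. They do not identify logarithmic factors, and the family of subspaces may be exponentially large.

Section 2 presents the test and Section 3 the main theorems. Section 4 treats unknown heteroscedasticity and linear null hypotheses of any dimension. Section 5 contains the proofs.

**2. Description of the procedure.** Throughout, $n\ge3$, $|\cdot|$ is the Euclidean norm (not divided by $\sqrt n$) and $g$ is a standard normal vector.

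ASSUMPTION E. The $\varepsilon_i$ are independent, and $\mathbb E e^{z\varepsilon_i}\le e^{z^2\tau^2/2}$ for all real $z$ and a known $\tau>0$.

ASSUMPTION M. There is a finite set $\mathcal N\subset\mathcal M_0$ such that every element of $\mathcal M_0$ is within distance $\tau$ of $\mathcal N$.

Fix a level $\alpha\in(0,1)$ and put $b=1+\ln(6\,\#\mathcal N/\alpha)$. If $\Theta$ is a fixed bounded subset of a Euclidean space, $\mu(x;\theta)$ is Lipschitz in $\theta$ uniformly in $x$, and $1/\tau$ is at most polynomial in $n$, one can take $b=O(\ln n)$. The variances $\sigma_i^2=\operatorname{Var}\varepsilon_i$ may differ. They are taken as known until Section 4.

A *sieve* is a finite family $\mathcal H$ of pairs $(P_h,x_h)$, where $P_h$ is an orthogonal projection of rank $d_h$ and the weights satisfy

$$x_h\ge1,\qquad \sum_h e^{-x_h}\le1.$$

Such weights come from model selection; see Birgé and Massart (2001). Put

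$$v(d,x)=\sqrt{dx}+x,\qquad v_h=v(d_h,x_h).$$

Let $\widehat\mu$ minimize $|Y-\mu|$ over $\mathcal N$, and let $\widehat U=Y-\widehat\mu$. With $p_{ij}(h)$ denoting the entries of $P_h$, define

$$\widehat T_h=\widehat U'P_h\widehat U-\sum_i p_{ii}(h)\sigma_i^2.\tag{2.1}$$

The test is

$$\widetilde h=\arg\max_h\{\widehat T_h-\gamma v_h\},\qquad\text{reject }H_0\text{ if }\widehat T_{\widetilde h}>\gamma v_{\widetilde h}.\tag{2.2}$$

Here $\gamma=(C_0+32)\,b\tau^2$, where $C_0$ is the absolute constant in (5.7) below. As in Guerre and Lavergne (2005), the penalty grows like the standard deviation of the statistic and not like its variance. The nonasymptotic calibration follows Baraud, Huet and Laurent (2003).

EXAMPLE 1 (Piecewise polynomials). Take about $\ln n$ binwidths $h$ on $[0,1]^p$, with equal weights. For small $h$, the penalty $v_h$ is of order $h^{-p/2}\sqrt{\ln\ln n}$, as in Guerre and Lavergne (2005).

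EXAMPLE 2 (Sparse expansions). Take all spans of $k\ge1$ elements of a basis, with weight $k(1+\ln n)$. The result is a thresholding test.

PROPOSITION 1. *Under Assumptions* E *and* M, *the test* (2.2) *has level at most* $\alpha$. *Its power at* $m$ *is at least* $1-\alpha$ *whenever*

$$\min_{\mu\in\mathcal N}\ \max_h\ |P_h(m-\mu)|^2/v_h\ \ge\ 7\gamma.\tag{2.3}$$

This is a routine bound. The point of the paper is that a condition of the form (2.3) is nearly necessary for detection by any method.

**3. Main results.** Fix any $\beta\in(0,1/2)$ and write

$$L_n=\exp\{C_\beta(\ln n)^{1/2+\beta}\}=n^{o(1)}.$$

Each statement below holds for a large enough constant $C_\beta$ that depends on $\beta$ only. The letters $c$ and $C$ denote positive absolute constants. A test is a measurable map $\varphi:\mathbb R^n\to[0,1]$.

3.1. *Comparison with an arbitrary test.*

THEOREM 1. *Let* $\varphi$ *be any test, let* $\sigma>0$, *and let*

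$$\mathcal A=\Big\{m:\ \mathbb E\varphi(m+\sigma g)\ge\tfrac12+\sup_{\mu\in\mathcal M_0}\mathbb E\varphi(\mu+\sigma g)\Big\}$$

*be the set of alternatives it detects under* $N(0,\sigma^2)$ *errors. Suppose that Assumption* M *holds and that* $L_nb^2\tau^2\le\sigma^2$. *Then there is a sieve such that, for all errors satisfying Assumption* E, *the test* (2.2) *has level at most* $\alpha$ *and power at least* $1-\alpha$ *at every* $m\in\mathcal A$.

One sieve serves all of $\mathcal A$. If $\varphi$ adapts to a family of classes, so does the smooth test.

To restate this in terms of rates, let $\mathcal M_0=\{0\}$. Let $\Gamma\subset\mathbb R^n$ be star-shaped about $0$, let $N(\cdot)$ be any seminorm, and put $\Gamma(\rho)=\{m\in\Gamma:N(m)\ge\rho\}$. The minimax separation radius $\rho_n^*$ is the infimum of those $\rho$ for which some test has $\Gamma(\rho)\subset\mathcal A$.

COROLLARY 1. *Let Assumption* E *hold with* $\tau=\sigma$. *For every* $\rho>\sqrt{bL_n}\,\rho_n^*$, *some test* (2.2) *has power at least* $1-\alpha$ *throughout* $\Gamma(\rho)$.

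3.2. *A geometric formula for the detection threshold.* For a nonempty $\Delta\subset\mathbb R^n$, let $\sigma_*^2(\Delta)$ be the supremum of the $\sigma^2$ for which some test satisfies

$$\mathbb E\varphi(\delta+\sigma g)-\mathbb E\varphi(\sigma g)\ge\tfrac12\qquad\text{for all }\delta\in\Delta,\tag{3.1}$$

with $\sigma_*^2(\Delta)=0$ if there is none. Define

$$\omega(\Delta)=\sup_{\mathcal H}\ \inf_{\delta\in\Delta}\ \max_h\ \frac{|P_h\delta|^2}{\sqrt{d_hx_h}+x_h},$$

where the supremum is over all sieves. This index involves only the Euclidean geometry of $\Delta$.

THEOREM 2. *For every nonempty* $\Delta\subset\mathbb R^n$,

$$c\,\omega(\Delta)\le\sigma_*^2(\Delta)\le L_n\,\omega(\Delta).$$

The same holds, with $c$ depending on $\alpha$, if (3.1) is replaced by the requirement that both error probabilities be at most $\alpha\le1/4$. For a subset of the unit sphere, the critical radius of Abdalla, Paouris and Vershynin (2026) is thus $n^{o(1)}\omega(\Delta)^{-1/2}$.

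Sieves with one member give the usual bound by Kolmogorov widths. Sieves made of lines give the usual bound by metric entropy. General sieves interpolate between the two, in the manner of the nonlinear widths of Temlyakov (1998). By Theorem 2, nothing else affects the exponent of the rate.

The factor $L_n$ cannot be replaced by a constant.

PROPOSITION 2. *For all large* $n$ *there is a set* $\Delta\subset\mathbb R^n$ *with* $\sigma_*^2(\Delta)\ge c\,(\ln n/\ln\ln n)\,\omega(\Delta)>0$.

The example is the familiar sparse one, where counting exceedances beats quadratic forms; see Donoho and Jin (2004). We do not know whether $L_n$ can be reduced to a power of $\ln n$.

3.3. *Lower bounds from quadratic forms.* The difficult half of Theorem 2 is deduced from the next result.

THEOREM 3. *Let* $\delta$ *take finitely many values in* $\{|\delta|^2\le n\}$. *Suppose that, for some* $0<\lambda\le1/L_n$, *every orthogonal projection* $P$ *and every* $x\ge1$,

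$$\mathbb P\big(|P\delta|^2>\lambda\,v(\operatorname{rk}P,x)\big)\le e^{-x}.\tag{3.2}$$

*Then, for* $g$ *independent of* $\delta$, *the Kullback divergence of the law of* $\delta+g$ *from that of* $g$ *is less than* $1/2$.

The idea is as follows. The log-likelihood ratio is convex, and its first two derivatives are proportional to the posterior mean and covariance. Observe the same $\delta$ twice, with independent noise. Condition (3.2) forces the two posterior means to be nearly orthogonal, and likewise the two covariances. We show that for a convex function this is possible only if its Hermite expansion is concentrated on high degrees. The Kullback divergence would then grow like a high power of the signal-to-noise ratio over a long range, which is impossible since $|\delta|^2\le n$.

The middle step is the following inequality, in which $\|\cdot\|$ is the Frobenius norm of a tensor.

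THEOREM 4. *Let* $F:\mathbb R^n\to\mathbb R$ *be smooth and convex, with bounded derivatives of every positive order. Put* $w_r=\|\mathbb E\nabla^rF(g)\|^2/(r-1)!$. *Then, for all* $r\ge3$,

$$w_r\le A_r\big(w_2\,\mathbb E\|\nabla^2F(g)\|^2\big)^{1/2},\qquad A_r=(\ln n)^{C_\beta r^{1+\beta}}.$$

For monotone Boolean functions, Talagrand (1996) and Benjamini, Kalai and Schramm (1999) showed that the first Fourier level controls the others. Theorem 4 is a counterpart for convex functions and the second level. De and Servedio (2019) prove lower bounds of a different kind on the first Hermite levels of convex sets.

**4. Extensions to unknown heteroscedasticity and large linear models.** When the $\sigma_i^2$ are unknown, we follow Guerre and Lavergne (2005) and delete the diagonal:

$$\widehat T_h=\sum_{i\ne j}p_{ij}(h)\widehat U_i\widehat U_j.\tag{4.1}$$

Let $\mathcal N(m)=\{\mu\in\mathcal N:|m-\mu|\le\operatorname{dist}(m,\mathcal N)+\tau\sqrt{8b}\}$ be the set of nearly best fits to $m$.

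THEOREM 5. (i) *Under the conditions of Theorem* 1, *the test based on* (4.1) *has level at most* $\alpha$. *With the same sieve, it has power at least* $1-\alpha$ *at every* $m\in\mathcal A$ *such that*

$$\sum_i(m_i-\mu_i)^4\le\gamma^2\qquad\text{for all }\mu\in\mathcal N(m).\tag{4.2}$$

(ii) *Let* $\mathcal M_0$ *be a linear subspace of any dimension. Use least-squares residuals in* (2.1) *and take* $b=1+\ln(6/\alpha)$. *Then Theorem* 1 *holds without Assumption* M, *with* $\mathcal A$ *replaced by* $\{m:m+\mathcal M_0\subset\mathcal A\}$.

For departures of uniform size $\rho$, condition (4.2) reads $\rho\le\sqrt\gamma\,n^{-1/4}$. At the Hölder rate $n^{-2s/(4s+p)}$ this corresponds to the threshold $s=p/4$ found in Guerre and Lavergne (2005).

No test can do without such a restriction. With known variance $\sigma^2$, the chi-squared test detects all vectors with entries $\pm\rho$ once $n\rho^4\ge C\sigma^4$. But if $\rho^2\le\tau^2/2$, independent random signs $\pm\rho$ added to $N(0,\tau^2/2)$ errors themselves satisfy Assumption E. A test that is valid for unknown variances therefore has power at most $\alpha$ at one of these vectors.

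**5. Proofs.** Sections 5.1 and 5.2 establish two lemmas on tensors. Section 5.3 derives Theorem 4 from them, and Section 5.4 derives Theorem 3. Section 5.5 analyzes the test, and Sections 5.6 and 5.7 prove the remaining statements.

A tensor is an array with finitely many indices, called modes. For a set $A$ of modes, $T_{[A]}$ is the matrix whose rows are indexed by the modes in $A$ and whose columns are indexed by the others. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the Frobenius inner product and norm, $\|\cdot\|_{\rm op}$ for the operator norm, and $\|\cdot\|_a$ for the $\ell_a$ norm of the singular values.

5.1. *Gaussian contractions.* Let $G$ be a set of $q$ modes, and let $\mathbf g=(g_u)_{u\in G}$ be independent standard normal vectors. Write $T(\mathbf g)$ for the tensor obtained by contracting each mode $u\in G$ of $T$ with $g_u$. The map $T\mapsto T(\mathbf g)$ is an isometry into $L^2$. For a tensor-valued function $Z$ of $\mathbf g$, put $Z^\circ=\mathbb E[Z\otimes\bigotimes_{u\in G}g_u]$. Then

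$$\mathbb E\langle T(\mathbf g),Z\rangle=\langle T,Z^\circ\rangle,$$

and $Z\mapsto Z^\circ(\mathbf g)$ is an orthogonal projection in $L^2$.

The next lemma is an elementary case of the iterated noncommutative Khintchine inequalities of Haagerup and Pisier (1993).

LEMMA 1. *Let* $R$ *be a set of modes disjoint from* $G$. *Let* $T$ *and* $D$ *be tensors of the same format, and let* $Z$ *be bounded.*

(i) $\mathbb E\|T(\mathbf g)_{[R]}D(\mathbf g)_{[R]}'\|^2\le3^q\max_{A\subset G}\|T_{[R\cup A]}D_{[R\cup A]}'\|^2$.

(ii) *If* $\|Z_{[R]}\|_{\rm op}\le1$ *everywhere, then* $\|Z^\circ_{[R\cup A]}\|_{\rm op}\le1$ *for all* $A\subset G$.

(iii) $\mathbb E\|Z^\circ(\mathbf g)_{[R]}\|_{4/3}^{4/3}\le3^{q/3}\,\mathbb E\|Z_{[R]}\|_{4/3}^{4/3}$.

PROOF. For matrices $T_a,D_a$ and independent standard normal scalars $\zeta_a$,

$$\mathbb E\Big\|\sum_{a,e}\zeta_a\zeta_eT_aD_e'\Big\|^2=\Big\|\sum_aT_aD_a'\Big\|^2+\sum_{a,e}\|T_aD_e'\|^2+\sum_{a,e}\langle T_aD_e',T_eD_a'\rangle.$$

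The third term is at most the second. The first term places the contracted mode among the columns, and the second places it among the rows. Integrating the $g_u$ one at a time bounds the left side of (i) by $\sum_{A\subset G}2^{\#A}\|T_{[R\cup A]}D_{[R\cup A]}'\|^2$, which gives (i).

Fix $A\subset G$. Put $x=(g_u)_{u\in A}$ and $y=(g_u)_{u\in G\setminus A}$, and write $Z(x,y)$ for the matrix $Z_{[R]}$. Consider the operator $(\mathcal Z\phi)(x)=\mathbb E_yZ(x,y)\phi(y)$ between vector-valued $L^2$ spaces. The matrix $Z^\circ_{[R\cup A]}$ is its compression to multilinear functions. Since $\|\mathcal Z\|_{\rm op}\le\sup\|Z(x,y)\|_{\rm op}$, part (ii) follows.

With independent copies $\tilde x,\tilde y$, Hölder's inequality also gives, for any $Z\in L^4$,

$$\|Z^\circ_{[R\cup A]}\|_4^4\le\|\mathcal Z\|_4^4=\mathbb E\operatorname{tr}[Z(x,y)Z(\tilde x,y)'Z(\tilde x,\tilde y)Z(x,\tilde y)']\le\mathbb E\|Z_{[R]}\|_4^4.$$

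By (i) with $T=D=Z^\circ$, the projection $Z\mapsto Z^\circ(\mathbf g)$ has norm at most $3^{q/4}$ for the norm $(\mathbb E\|\cdot\|_4^4)^{1/4}$. Being self-adjoint, it obeys the same bound for the dual norm. This is (iii). □

5.2. *Pendant pairs of modes.* For distinct modes $i,j$, say that $V$ is *$(i,j)$-bounded* if $\|V_{[A]}\|_{\rm op}\le1$ for every set $A$ that contains exactly one of $i$ and $j$.

LEMMA 2. *Let* $T$ *have modes* $0,1,\dots,r$, *where* $r\ge2$, *mode* $0$ *has any dimension and the other modes have dimension* $n$. *There are distinct* $i,j\in\{1,\dots,r\}$, *an integer* $1\le d\le n$ *and an* $(i,j)$-*bounded tensor* $V$ *such that*

$$\operatorname{rk}V_{[i]}\le d,\qquad\langle T,V\rangle\ge\sqrt d\,\|T\|/K_r,\qquad K_r=(\ln n)^{C_\beta r^{1+\beta}}.$$

This is an analytic version of a theorem of Mader (1973): every graph has two vertices $i,j$ such that isolating $i$ is a minimum cut between them. Queyranne (1998) extended that theorem to symmetric submodular functions. Our recursion is modeled on the contraction step of Gomory and Hu (1961). The link between random contractions of tensors and minimum cuts appears in Horodecki, Oppenheim and Winter (2007). None of these results is used below.

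PROOF. Assume $\|T\|=1$. In this proof, $K_r\ge1$ denotes the best constant that is valid for all numbers of modes up to $r$.

*Step 1: the case $r=2$.* The matrices $T_{[1]}T_{[1]}'$ and $T_{[2]}T_{[2]}'$ have trace one. For $0\le a\le\lceil\log_2(4n)\rceil$, let $P_a$ and $Q_a$ be their respective spectral projections for $(2^{-a-1},2^{-a}]$, acting on modes 1 and 2. The omitted eigenvalues of each matrix sum to at most $1/4$, so $\sum_{a,e}\|P_aQ_eT\|^2\ge1/2$. Hence $\|P_aQ_eT\|^2\ge c/\ln^2n$ for some $(a,e)$. By symmetry we may assume $a\le e$.

Put $V=2^{a/2}P_aQ_eT$ and $d=\operatorname{rk}P_a\le2^{a+1}$. Then $\|V_{[1]}\|_{\rm op}\le1$ and $\|V_{[2]}\|_{\rm op}\le2^{(a-e)/2}\le1$, so $V$ is $(1,2)$-bounded. Also $\operatorname{rk}V_{[1]}\le d$ and $\langle T,V\rangle=2^{a/2}\|P_aQ_eT\|^2$. Thus $K_2\le C\ln^2n$.

*Step 2: contracting some modes.* Let $r\ge3$ and $2\le l<r$. Put $G=\{l+1,\dots,r\}$ and $q=r-l$. We have $\mathbb E\|T(\mathbf g)\|^2=1$, and Lemma 1(i) with $R=\varnothing$ gives $\mathbb E\|T(\mathbf g)\|^4\le3^q$. By Hölder's inequality, $\mathbb E\|T(\mathbf g)\|\ge3^{-q/2}$.

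Apply the induction hypothesis to $T(\mathbf g)$ for each $\mathbf g$, and round $d$ up to a power of two. There are at most $Cl^2\ln n$ possible triples $(i,j,d)$. So, for one fixed triple, there is a measurable function $Z$ of $\mathbf g$, everywhere $(i,j)$-bounded and with $\operatorname{rk}Z_{[i]}\le d$, such that

$$\mathbb E\langle T(\mathbf g),Z\rangle\ge\nu\sqrt d,\qquad\nu=\frac{3^{-q/2}}{Cl^2K_l\ln n}.$$

(Take a measurable maximizer of $\langle T(\mathbf g),\cdot\rangle$ over the compact set of such tensors.) Let $D=Z^\circ$. By Lemma 1(ii), $D$ is $(i,j)$-bounded.

Write $\mathsf T=T(\mathbf g)_{[i]}$ and $\mathsf D=D(\mathbf g)_{[i]}$, so that $\mathbb E\langle\mathsf T,\mathsf D\rangle\ge\nu\sqrt d$. In particular $\xi=(\mathbb E\|\mathsf T\mathsf D'\|^2)^{1/2}$ is positive. Lemma 1(iii) gives $\mathbb E\|\mathsf D\|_{4/3}^{4/3}\le3^{q/3}d$. Let $\Pi$ project on the left singular vectors of $\mathsf D$ whose singular values exceed $\xi$. Then

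$$\mathbb E\operatorname{rk}\Pi\le\xi^{-4/3}3^{q/3}d,\qquad\mathbb E\|(I-\Pi)\mathsf D\|^2\le\xi^{2/3}3^{q/3}d.$$

By the Cauchy–Schwarz inequality,

$$\nu\sqrt d\le\mathbb E\operatorname{tr}(\mathsf T\mathsf D'\Pi)+\mathbb E\langle\mathsf T,(I-\Pi)\mathsf D\rangle\le2\,\xi^{1/3}3^{q/6}\sqrt d.$$

Hence $\xi\ge\nu^33^{-q/2}/8$. By Lemma 1(i), there is a set $B=\{i\}\cup A$, with $A\subset G$, for which

$$\widetilde T=T_{[B]}D_{[B]}'\qquad\text{satisfies}\qquad\|\widetilde T\|\ge\nu^33^{-q}/8.\tag{5.1}$$

Note that $0\notin B$, $j\notin B$ and $\#B\le r-l+1<r$.

*Step 3: recursion inside $B$.* Regard $\widetilde T$ as a tensor whose modes are those of $B$ together with one new mode $*$, its column index. For a tensor $\widetilde V$ of this format, define $V$ by $V_{[B]}=\widetilde V_{[B]}D_{[B]}$. Then $\langle T,V\rangle=\langle\widetilde T,\widetilde V\rangle$. Since $V$ arises by applying a linear map to mode $*$, we also have $\operatorname{rk}V_{[u]}\le\operatorname{rk}\widetilde V_{[u]}$ for $u\in B$.

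Suppose first that $B=\{i\}$. For some $\tilde d$, the $\tilde d$th singular value of $\widetilde T$ is at least $\|\widetilde T\|/\{\tilde d(1+\ln n)\}^{1/2}$. Let $\widetilde V$ be the partial isometry formed from the first $\tilde d$ pairs of singular vectors. Then $\langle\widetilde T,\widetilde V\rangle\ge\{\tilde d/(1+\ln n)\}^{1/2}\|\widetilde T\|$, and $V$ is $(i,j)$-bounded because $D$ is.

Suppose next that $\#B\ge2$. Apply the induction hypothesis to $\widetilde T$, with $*$ in the role of mode 0. It gives $\tilde\imath,\tilde\jmath\in B$ and an $(\tilde\imath,\tilde\jmath)$-bounded $\widetilde V$. We claim that $V$ is also $(\tilde\imath,\tilde\jmath)$-bounded.

Take any partition of the modes of $V$ that separates $\tilde\imath$ from $\tilde\jmath$. Write its two sides as $B_1\cup E_1$ and $B_2\cup E_2$, where $B_1,B_2$ partition $B$ and $E_1,E_2$ partition its complement. Label them so that $j\in E_2$. Up to the ordering of indices,

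$$V_{[B_1\cup E_1]}=(\widetilde V_{[B_1]}\otimes I_{E_1})\,(I_{B_2}\otimes D_{[B\cup E_1]}),$$

where the modes $B$ of $D$ are identified with $*$. The first factor has operator norm at most one, because $B_1$ contains exactly one of $\tilde\imath,\tilde\jmath$. So does the second, because $B\cup E_1$ contains $i$ but not $j$. This proves the claim.

In both cases, (5.1) gives

$$K_r\le\max\{K_{r-1},\ C^r(\ln n)^4K_l^3K_{r-l+1}\}.$$

*Step 4: solving the recursion.* Write $K_{u+1}=(\ln n)^{a(u)}$. Since $\ln n\ge\ln3>1$, there is an absolute constant $C_1$ such that $a(1)\le C_1$ and

$$a(u)\le\max\{a(u-1),\ 3a(u_1)+a(u-u_1)+C_1u\},\qquad1\le u_1<u.$$

Define $\epsilon$ by $3(2\epsilon)^\beta=1/2$. For $u\le1/\epsilon$, the choice $u_1=1$ bounds $a(u)$ in terms of $\beta$ alone. For $u>1/\epsilon$, take $u_1=\lceil\epsilon u\rceil\le2\epsilon u$. Then

$$3u_1^{1+\beta}+(u-u_1)^{1+\beta}\le u^\beta(u-u_1/2)\le(1-\epsilon/2)u^{1+\beta}.$$

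By induction, $a(u)\le C_\beta u^{1+\beta}$ for a large enough $C_\beta\ge2C_1/\epsilon$. □

5.3. *Proof of Theorem* 4. Apply Lemma 2 to the symmetric tensor $T=\mathbb E\nabla^rF(g)$, with a mode 0 of dimension one. By symmetry we may take $(i,j)=(1,2)$. Let $G=\{3,\dots,r\}$, $q=r-2$ and

$$H=\nabla^2F\big((g_3+\dots+g_r)/\sqrt q\big).$$

Gaussian integration by parts in each $g_u$ gives $H^\circ=q^{-q/2}T$. Therefore $\langle T,V\rangle=q^{q/2}\,\mathbb E\langle H,Z\rangle$, where $Z=V(\mathbf g)_{[1]}$.

Let $P$ project on the column space of $V_{[1]}$. Then $Z=PZ$ and $\operatorname{rk}P\le d$. Convexity gives $H\succeq0$, so

$$\langle H,Z\rangle=\operatorname{tr}(H^{1/2}P\,ZH^{1/2})\le\{\operatorname{tr}(PH)\}^{1/2}\{\operatorname{tr}(HZ'Z)\}^{1/2}.$$

For the first factor, $\mathbb E\operatorname{tr}(PH)\le\sqrt d\,\|\mathbb EH\|=\sqrt{dw_2}$. For the second, Lemma 1(i) and the $(1,2)$-boundedness of $V$ give

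$$\mathbb E\|Z'Z\|^2=\mathbb E\|ZZ'\|^2\le3^q\|V\|^2\le3^qd.$$

It follows that

$$\sqrt d\,\|T\|/K_r\le q^{q/2}(dw_2)^{1/4}\big(3^qd\,\mathbb E\|H\|^2\big)^{1/4}.$$

The dimension $d$ cancels. Since $q^q\le e^q(r-1)!$ and $e\sqrt3<5$, we obtain $w_r\le5^rK_r^2(w_2\,\mathbb E\|H\|^2)^{1/2}$. □

5.4. *Proof of Theorem* 3. For $t\ge0$, let $Y_t=\sqrt t\,\delta+g$, and let $\mathcal K(t)$ be the Kullback divergence of its law from that of $g$. We assume (3.2) for some $\lambda>0$, together with $\mathcal K(1)\ge1/2$, and show that $\lambda>1/L_n$.

*Step 1: choice of the signal-to-noise ratio.* Write $\mathsf I$ for mutual information. We use the identities

$$\frac{d}{dt}\mathsf I(\delta;Y_t)=\tfrac12\mathbb E\operatorname{tr}\operatorname{Cov}(\delta|Y_t),\qquad\frac d{dt}\mathbb E\operatorname{tr}\operatorname{Cov}(\delta|Y_t)=-\mathbb E\|\operatorname{Cov}(\delta|Y_t)\|^2;$$

see Guo, Shamai and Verdú (2005) and Payaró and Palomar (2009). Put $\psi(t)=\mathbb E|\mathbb E[\delta|Y_t]|^2\le n$. Since $\mathcal K(t)=t\,\mathbb E|\delta|^2/2-\mathsf I(\delta;Y_t)$, the identities become

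$$\dot{\mathcal K}(t)=\psi(t)/2,\qquad\dot\psi(t)=\mathbb E\|\operatorname{Cov}(\delta|Y_t)\|^2.$$

Thus $\psi$ is nondecreasing, and $\psi(1)\ge2\mathcal K(1)\ge1$.

Let $k=\lceil\sqrt{\ln n}\,\rceil$, and fix $t$ maximizing $\psi(t)/t^k$ over $[1,\infty)$. Then

$$t\le n^{1/k},\qquad t\dot\psi(t)\le k\psi(t),\qquad\psi(2t)\le2^k\psi(t).\tag{5.2}$$

Consider the log-likelihood ratio $f(y)=\ln\mathbb E\exp(\sqrt t\,\delta'y-t|\delta|^2/2)$. It is convex, and its derivatives of every positive order are bounded. Write $Y=Y_t$ and

$$u=\nabla f(Y)=\sqrt t\,\mathbb E[\delta|Y],\qquad H=\nabla^2f(Y)=t\operatorname{Cov}(\delta|Y).$$

Put $J=\mathbb E|u|^2=t\psi(t)\ge1$. By (5.2), $\mathbb E\|H\|^2\le kJ$.

Let $\widetilde Y=\sqrt t\,\delta+\tilde g$ be a second observation of the same $\delta$, with independent noise, and define $\tilde u$ and $\widetilde H$ from it. We bound

$$S=\mathbb E\,u'\tilde u+\mathbb E\langle H,\widetilde H\rangle$$

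from below and from above.

*Step 2: lower bound on $S$.* For each value of $\delta$, consider the convex function $F=f(\sqrt t\,\delta+\cdot)$. Let $\bar w_r$ be the average of its $w_r$ over $\delta$. Conditional independence and Parseval's identity for Hermite expansions give

$$S=\bar w_1+\bar w_2,\qquad\sum_{r\ge1}\bar w_r=J,\qquad\sum_{r\ge1}(r-1)\bar w_r=\mathbb E\|H\|^2\le kJ.$$

Hence $S\le J$ and $\sum_{r\le2k}\bar w_r\ge J/2$. Theorem 4 and the Cauchy–Schwarz inequality give $\bar w_r\le A_{2k}\sqrt{kSJ}$ for $3\le r\le2k$. So $J/2\le3k^{3/2}A_{2k}\sqrt{SJ}$, that is,

$$S\ge J/(36k^3A_{2k}^2).\tag{5.3}$$

*Step 3: projections chosen from $\widetilde Y$.* Put $M=2^{k+1}J$. An orthogonal change of variables maps $(Y,\widetilde Y)$ to a copy of $Y_{2t}$ and an independent standard normal vector. Mutual information is at most the divergence of the joint law from any product law, so

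$$\mathsf I(Y;\widetilde Y)\le\mathcal K(2t)\le t\psi(2t)\le2^kJ\le M-1.$$

Draw $\delta^*$ from the posterior distribution given $Y$, conditionally independently of $(\delta,\widetilde Y)$. Then $\delta^*$ has the law of $\delta$. By data processing, $\mathsf I(\delta^*;\widetilde Y)\le M-1$. Also $t\,\mathbb E[\delta^*\delta^{*\prime}|Y,\widetilde Y]=uu'+H$.

Define $x(\delta,P)\ge0$ by $|P\delta|^2=\lambda\,v(\operatorname{rk}P,x(\delta,P))$. For fixed $P$, (3.2) implies

$$\mathbb E e^{x(\delta,P)/2}\le e^{1/2}+e^{-1/2}<e.$$

Now let $P$ be a measurable function of $\widetilde Y$. Apply the entropy inequality $\mathbb E_Q\phi\le\mathrm{KL}(Q\|Q_0)+\ln\mathbb E_{Q_0}e^\phi$, with $Q$ the law of $(\delta^*,\widetilde Y)$ and $Q_0$ the product of its marginals. It gives $\mathbb E\,x(\delta^*,P)\le2M$. Consequently

$$\mathbb E|Pu|^2+\mathbb E\operatorname{tr}(PH)=t\,\mathbb E|P\delta^*|^2\le2t\lambda\big\{(M\,\mathbb E\operatorname{rk}P)^{1/2}+M\big\}.\tag{5.4}$$

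The right side is at most $4t\lambda M$ when $\mathbb E\operatorname{rk}P\le M$.

*Step 4: upper bound on $S$.* Taking for $P$ the projection on $\tilde u$ gives

$$\mathbb E\,u'\tilde u\le(J\,\mathbb E|Pu|^2)^{1/2}\le2M\sqrt{t\lambda}.$$

For $z>0$, let $P_z$ be the spectral projection of $\widetilde H$ for $(z,\infty)$. Since $\mathbb E\|\widetilde H\|^2\le M$ and $M\ge1$,

$$\mathbb E\operatorname{rk}P_z\le M\min(n,z^{-2}),\qquad\widetilde H\preceq\widetilde HP_1+\int_0^1P_z\,dz.$$

For the large eigenvalues, integrate by parts in $g$, given $(\delta,\tilde g)$, and use (5.4):

$$\mathbb E\langle H,\widetilde HP_1\rangle=\mathbb E\,(\widetilde Hg)'P_1u\le(\mathbb E\|\widetilde H\|^2\ \mathbb E|P_1u|^2)^{1/2}\le2M\sqrt{t\lambda}.$$

For the small eigenvalues, (5.4) gives

$$\int_0^1\mathbb E\operatorname{tr}(P_zH)\,dz\le2t\lambda M\int_0^1\{\min(\sqrt n,1/z)+1\}\,dz=t\lambda M(4+\ln n).$$

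Since $H\succeq0$, these three bounds show that

$$S\le2^{k+1}J(8+\ln n)\sqrt{t\lambda}\qquad\text{if }t\lambda\le1.\tag{5.5}$$

*Step 5: conclusion.* By (5.3) and (5.5),

$$(t\lambda)^{-1/2}\le72\cdot2^kk^3A_{2k}^2(8+\ln n),\tag{5.6}$$

and (5.6) is trivial if $t\lambda>1$. Using $t\le n^{1/k}$, and enlarging $C_\beta$ as needed, we obtain

$$\ln(1/\lambda)\le\frac{\ln n}k+C_\beta k^{1+\beta}\ln\ln n.$$

For our choice of $k$, the right side is $O((\ln n)^{1/2+\beta})$. Hence $\lambda>1/L_n$. □

5.5. *Proof of Proposition* 1. We treat (2.1) and (4.1) together. For the power of (4.1) we also assume (4.2).

Under Assumption E, the Hanson–Wright inequality [Rudelson and Vershynin (2013)] states that, for any matrix $W$ and any $y>0$,

$$\mathbb P\big(|\varepsilon'W\varepsilon-\mathbb E\varepsilon'W\varepsilon|>C_0\tau^2(\|W\|\sqrt y+\|W\|_{\rm op}\,y)\big)\le2e^{-y}.\tag{5.7}$$

Also, $\mathbb P(|w'\varepsilon|>\tau|w|\sqrt{2y})\le2e^{-y}$ for any vector $w$.

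Let $D_h=0$ for (2.1), and let $D_h$ be the diagonal part of $P_h$ for (4.1). Put $W_h=P_h-D_h$, so that $\|W_h\|^2\le d_h$ and $\|W_h\|_{\rm op}\le1$. Since $bx_h\ge x_h+b-1$, a union bound shows that the following hold together with probability at least $1-\alpha$, for all $h$ and all $\mu\in\mathcal N$:

$$\begin{aligned}|\varepsilon'W_h\varepsilon-\mathbb E\varepsilon'W_h\varepsilon|&\le C_0b\tau^2v_h,\\|(m-\mu)'W_h\varepsilon|&\le\tau\sqrt{2bx_h}\,|W_h(m-\mu)|,\\|(m-\mu)'\varepsilon|&\le\tau\sqrt{2b}\,|m-\mu|.\end{aligned}$$

We work on this event and put $\delta=m-\widehat\mu$. For each $\mu\in\mathcal N$, the definition of $\widehat\mu$ and the third bound give

$$|\delta|^2-|m-\mu|^2\le\tau\sqrt{8b}\,(|\delta|+|m-\mu|).$$

Hence $\widehat\mu\in\mathcal N(m)$.

Next, $\widehat T_h=\delta'W_h\delta+2\delta'W_h\varepsilon+\varepsilon'W_h\varepsilon-\mathbb E\varepsilon'W_h\varepsilon$. Put $q_h=\delta'D_h\delta$. Then $|W_h\delta|\le|P_h\delta|+\sqrt{q_h}$, so

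$$2|\delta'W_h\varepsilon|\le\tfrac12|P_h\delta|^2+\tfrac12q_h+8b\tau^2x_h.$$

Therefore

$$\tfrac12|P_h\delta|^2-\tfrac32q_h-(C_0+8)b\tau^2v_h\le\widehat T_h\le\tfrac32|P_h\delta|^2+(C_0+8)b\tau^2v_h.$$

Under $H_0$, we have $|\delta|\le\tau+\tau\sqrt{8b}\le4\tau\sqrt b$. Thus $\widehat T_h\le\gamma v_h$ for every $h$, and the test accepts.

Under (2.3), some $h$ has $|P_h\delta|^2\ge7\gamma v_h$. Either $q_h=0$, or (4.2) gives $q_h\le\sqrt{d_h}\,(\sum_i\delta_i^4)^{1/2}\le\gamma v_h$. In both cases $\widehat T_h>\gamma v_h$, and the test rejects. □

5.6. *Proofs of Theorems* 1, 2 *and* 5 *and of Corollary* 1. We use the following observation twice. Suppose that weights $x_h\ge1$ satisfy $\sum_he^{-x_h}\le\Sigma$, with $\Sigma\ge1$. Multiplying them by $1+\ln\Sigma$ produces a sieve, and multiplies each $v_h$ by at most $1+\ln\Sigma$.

*Theorem* 2. The first inequality follows from Proposition 1 with $\mathcal M_0=\{0\}$, $\alpha=1/4$ and Gaussian errors.

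For the second, by homogeneity it suffices to assume (3.1) with $\sigma=1$ and to bound $\omega(\Delta)$ from below. Let $\lambda\le1$ be the value $1/L_n$ of Theorem 3. Choose a $(\sqrt\lambda/2)$-net $\Delta_0$ inside $\{\delta\in\Delta:|\delta|^2\le n\}$, with at most $N_0=(1+4\sqrt{n/\lambda})^n$ points.

Let $\delta$ be uniform on any nonempty subset of $\Delta_0$. By (3.1), the total variation distance between the laws of $\delta+g$ and $g$ is at least $1/2$. By Pinsker's inequality, so is the Kullback divergence. Theorem 3 then shows that (3.2) fails. So there is a pair $(P,x)$, with $x\ge1$, such that more than a fraction $e^{-x}$ of the subset satisfies $|P\delta|^2>\lambda\,v(\operatorname{rk}P,x)$.

We now run the usual greedy covering argument. Start from $\Delta_0$, record such a pair, delete the points it captures, and repeat. If $n_h$ points remain before step $h$, then

$$\sum_he^{-x_h}\le\sum_h\frac{n_h-n_{h+1}}{n_h}\le1+\ln N_0.$$

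Since $v_h\ge1$, every $\delta\in\Delta$ with $|\delta|^2\le n$ has $|P_h\delta|^2\ge\lambda v_h/4$ for some $h$. The remaining points of $\Delta$ are captured by the extra pair $(I,1)$, because $v(n,1)\le n$. After rescaling the weights,

$$\omega(\Delta)\ge\frac{\lambda}{4\{1+\ln(2+\ln N_0)\}}.$$

The denominator is $O(\ln n)$ and is absorbed by enlarging $C_\beta$.

*Theorems* 1 *and* 5(i). We may assume that $\mathcal A$ is nonempty. Let $L$ be the factor $L_n$ of Theorem 2. For each $\mu\in\mathcal N$, the test $\varphi(\mu+\cdot)$ satisfies (3.1) on $\mathcal A-\mu$. So some sieve has $\max_h|P_h(m-\mu)|^2/v_h\ge\sigma^2/(2L)$ for all $m\in\mathcal A$.

Pool these sieves and multiply the weights by $1+\ln\#\mathcal N\le b$. The left side of (2.3) is then at least $\sigma^2/(2Lb)$ on $\mathcal A$. This is at least $7\gamma$ when $\sigma^2\ge14(C_0+32)Lb^2\tau^2$. Section 5.5 gives both statements.

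*Theorem* 5(ii). Let $Q$ project on $\mathcal M_0^\perp$, and let $\Delta=\{Qm:m+\mathcal M_0\subset\mathcal A\}$. Then $\Delta\subset\mathcal A$, so Theorem 2 provides a sieve as above. Replace the range of each $P_h$ by its image under $Q$. This does not increase $d_h$, and does not decrease $|P_h\delta|$ for $\delta\in\mathcal M_0^\perp$. Now $P_h\widehat U=P_h(Qm+\varepsilon)$, so Proposition 1 applies with null hypothesis $\{0\}$ and regression function $Qm$.

*Corollary* 1. For $\rho_0>\rho_n^*$, Theorem 2 gives $\omega(\Gamma(\rho_0))\ge\sigma^2/L$, unless the set is empty. Since $\Gamma$ is star-shaped, $\Gamma(a\rho_0)\subset a\Gamma(\rho_0)$ for $a\ge1$. The index of the latter set is at least $a^2\sigma^2/L$, which exceeds $7\gamma$ once $a^2\ge CbL$. Apply Proposition 1. □

5.7. *Proof of Proposition* 2. Put $\ell=\ln n$ and $\eta=1/(\ell\sqrt n)$. Let $\Delta$ consist of the vectors in $\{0,\pm1\}^n$ with at least $n\eta/2$ nonzero entries.

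Take $\sigma^2=1/(24\ln\ell)$, and count the observations that exceed $1/2$ in absolute value. A noise term exceeds this value with probability at most $\ell^{-3}$. The count therefore has variance at most $n\ell^{-3}=o(n^2\eta^2)$, both under the null hypothesis and on $\Delta$. On $\Delta$, its mean is larger by at least $(1-2\ell^{-3})n\eta/2$. Chebyshev's inequality gives $\sigma_*^2(\Delta)\ge1/(24\ln\ell)$ for large $n$.

Now let $\delta$ have independent entries, equal to $\pm1$ with probability $\eta/2$ each and to $0$ otherwise. Then $\mathbb P(\delta\in\Delta)\to1$. The entries satisfy Assumption E with $\tau^2=4/\ell$. Indeed, for $|z|\le\ell/2$,

$$\mathbb Ee^{z\delta_i}\le1+\eta z^2e^{|z|}/2\le1+z^2/(2\ell),$$

and for $|z|>\ell/2$ we have $\mathbb Ee^{z\delta_i}\le e^{|z|}\le e^{2z^2/\ell}$.

For any sieve, $\mathbb E|P_h\delta|^2=\eta d_h\le v_h/\ell$. By (5.7) with $y=3x_h$, the probability that $|P_h\delta|^2>(1+12C_0)v_h/\ell$ for some $h$ is at most $2e^{-2}<1/2$. So some point of $\Delta$ violates none of these bounds, and $\omega(\Delta)\le(1+12C_0)/\ell$. Finally, the sieve $\{(I,1)\}$ shows that $\omega(\Delta)>0$. □
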